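\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\QQ}{{\mathfrak Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Composition operators and Noetherianity\\ in quasianalytic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
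We determine which quasianalytic Denjoy--Carleman classes, of Roumieu or Beurling type, have Noetherian local rings. In two or more variables this happens if and only if the weight sequence satisfies an explicit growth condition. The classical Denjoy classes satisfy it, so their rings of germs are Noetherian in every dimension, although Weierstrass division fails in them. When the condition fails, a composition operator with polynomial symbol has a kernel that is not finitely generated.
\end{abstract}

\section{Introduction}

This paper decides when the local rings of a quasianalytic Denjoy--Carleman class are Noetherian. The problem is one of loss of regularity. Ariza, Fern\'andez and Galbis \cite{afg} measured the regularity lost when a function in a Gelfand--Shilov class is composed with a polynomial. In local classes composition costs nothing. The loss appears instead in the inverse operations, when $f$ is recovered from $f\circ\psi$ \cite{bbb,bbk} or from a product $\varphi f$ \cite{closed}. In a quasianalytic class such losses govern the algebra: the ring of germs is Noetherian exactly when every linear equation that can be solved in formal power series can be solved without leaving the class.

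Childress \cite{childress} showed that Weierstrass division fails in these rings, and preparation fails as well \cite{abbnz,pr}. The classical proof of Noetherianity is therefore unavailable, and the question has been a long-standing open problem; see \cite{bm} and the survey \cite{survey}. Resolution of singularities \cite{bm,rsw} gives a topological form of Noetherianity. Belotto da Silva, Biborski and Bierstone \cite{bbb} proved that a germ formally divisible by another one is divisible by it in a larger class. We are not aware of any non-analytic class whose rings were known to be Noetherian in two or more variables, nor of a published counterexample.

Theorem \ref{th:main} shows that both answers occur and separates them. In Section 2 we prove that its condition is necessary, using a polynomial whose complex zeros are tangent to $\R^2$, as Thilliez \cite{closed} did for non-quasianalytic classes. Section 3 describes germs by holomorphic approximations on shrinking tubes, an idea that goes back to Dyn'kin \cite{dynkin} (see also \cite{powers}), and proves an identity principle for them. Section 4 adapts H\"ormander's Koszul complex method \cite{generators} to these approximations. In Section 5 we prove sufficiency. The main step there is to show that a germ vanishing formally on a variety is extremely small on the complex points of that variety throughout a tube. It uses resolution of singularities and a form of Tougeron's implicit function theorem \cite{tougeron}.

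\subsection{Local classes defined by a weight sequence}

\begin{definition}
A {\it quasianalytic weight sequence} is a sequence $M_k=k!\,m_k$, with $m_0=1$ and $m_k=\mu_1\cdots\mu_k$, such that
\begin{itemize}
\item[(W1)] $1\le\mu_1\le\mu_2\le\cdots$ and $\mu_k\to\infty$,
\item[(W2)] $\sup_k\mu_k^{1/k}<\infty$,
\item[(W3)] $\sum_k 1/(k\mu_k)=\infty$.
\end{itemize}
The Roumieu ring $\E_n^{\{M\}}$ consists of the germs at $0\in\R^n$ of real smooth functions $f$ such that, on some neighborhood of $0$,
$$|\partial^\alpha f|\le CA^{|\alpha|}M_{|\alpha|},\qquad\alpha\in\N_0^n,$$
for some $A,C>0$. For the Beurling ring $\E_n^{(M)}$ we require that, on some neighborhood, for every $A>0$ there is such a $C$. We write $\E_n^{[M]}$ for either ring.
\end{definition}

These are the usual hypotheses; bounded $\mu_k$ would give the analytic class. We use the following standard facts (see \cite{bm,survey}). The classes are stable under differentiation, composition, division by a coordinate and implicit functions. The ring $\E_n^{[M]}$ is local, with maximal ideal $\mm=(x_1,\dots,x_n)$ and $\mm$-adic completion $\R[[x]]$. By the Denjoy--Carleman theorem, a function of the class on a ball is determined by its Taylor series $\hat f$ at the center. In particular $\E_1^{[M]}$ is a discrete valuation ring.

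\begin{theorem}\label{th:main}
Let $M$ be a quasianalytic weight sequence and $n\ge2$. For each of the two types, the following are equivalent.
\begin{itemize}
\item[(a)] $\E_n^{[M]}$ is Noetherian.
\item[(b)] For every polynomial map $\psi:\R\to\R^n$ with $\psi(0)=0$, the kernel of $C_\psi:\E_n^{[M]}\to\E_1^{[M]}$, $f\mapsto f\circ\psi$, is a finitely generated ideal.
\item[(c)] For every $0<\theta<1$,
\begin{equation}\tag{N}\label{N}
\sup_{k\ge1}\ \frac{\mu_{\lceil k\exp(\mu_k^\theta)\rceil}}{\mu_k}<\infty.
\end{equation}
\end{itemize}
\end{theorem}

That (a) implies (b) is trivial. The other implications are Theorems \ref{th:negative} and \ref{th:positive}.

\begin{example}
(a) The Denjoy classes are given, for large $k$, by $\mu_k=\log k$, $\mu_k=\log k\,\log\log k$, and so on. They satisfy (\ref{N}), because $\lceil k\exp(\mu_k^\theta)\rceil\le k^2$ for large $k$ and $\mu_{k^2}=O(\mu_k)$. So do $\mu_k=(\log k)^s$, $0<s<1$, and every iterated logarithm.

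(b) Starting from $\mu_1=1$, alternate two kinds of intervals of indices. On the first kind keep $\mu_k$ constant, long enough to add $1$ to the series in (W3). On the second kind, of the form $[a,\lceil a\exp(\mu_a)\rceil]$, keep $\mu_k/k$ constant. The result is a quasianalytic weight sequence for which (\ref{N}) fails at the indices $a$.
\end{example}

\subsection{The associated function}

For $t>0$ put
$$h(t)=\inf_{j\ge0}m_jt^j,\qquad L(t)=-\log h(t),\qquad\kappa(t)=\#\{j:\mu_j\le1/t\}.$$
The function $h$ is increasing, and $h(t)=O(t^j)$ for every $j$. The sequence $m_jt^j$ is nonincreasing for $j\le\kappa(t)$ and equals $h(t)$ at $j=\kappa(t)$. From $L(t)=\sum_j\log^+(1/(t\mu_j))$ we get
\begin{equation}\label{eq:L}
\kappa(et)\le L(t)\le\kappa(t)\log(1/t),\qquad0<t<1.
\end{equation}
The letters $C$ and $c$ denote positive constants that may change from line to line.

\section{Negative results and the necessary condition}

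\begin{lemma}\label{lem:loss}
Assume that {\rm(\ref{N})} fails. There are an odd integer $q$ and a germ $f\in\E_2^{(M)}$ that vanishes on the zero set of $\varphi(x,y)=x^2+y^q$ and does not belong to $\varphi\,\E_2^{\{M\}}$.
\end{lemma}

\begin{proof}
There are $\theta<1$ and a sequence of indices $k\to\infty$ along which $\mu_{k'}/\mu_k\to\infty$, where $k'=\lceil k\exp(\mu_k^\theta)\rceil$. Fix an odd $q$ with $1-2/q>\theta$. For large $k$ in the sequence put
$$S=\min\big((\mu_{k'}/\mu_k)^{1/2},\log\mu_k\big),\qquad w=\frac1{\mu_k},\qquad a=\frac wS,\qquad\eps=\frac w{S^2},$$
$$b=2(2a)^{2/q},\qquad\lambda=\frac{k'\log(1/\eps)}{a^2}.$$
Then $S\to\infty$ and $b\to0$. Since $1/\eps\le\mu_{k'}$, we have $L(\eps)\le k'\log(1/\eps)=\lambda a^2$. Consider the entire functions
$$H(y)=h(w)\exp\Big(-k\cosh\frac{y-b}{Sw}\Big),\qquad g_k=H(y)\int_0^\lambda e^{-s\varphi}\,ds,$$
and $f_k=\varphi g_k=H-He^{-\lambda\varphi}$.

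{\it Upper bound for $f_k$.} For $|\im y|\le Sw$ we have
$$|H(y)|\le h(w)\exp\Big(-\frac k4\,e^{|\re y-b|/(Sw)}\Big).$$
We claim that $|He^{-\lambda\varphi}|\le h(\eps)$ if $|\re x|,|\re y|\le2$ and $|\im x|,|\im y|\le a$.

If $\re y\ge b/2$ then, as $a/b\to0$, we have $\re y^q\ge\frac12(b/2)^q=2a^2$. So $\re\varphi\ge a^2$ and the claim follows. If $\re y<b/2$ then
$$|He^{-\lambda\varphi}|\le\exp\Big(C\lambda-\frac k4e^{b/(2Sw)}\Big).$$
Here $b/(2Sw)\ge\mu_k^{1-2/q}/S^2$, whereas $\lambda\le2k\mu_k^3\exp(\mu_k^\theta)$. So for large $k$ the last bound is at most $e^{-\lambda}\le h(\eps)$, and the claim is proved.

We apply the Cauchy inequalities with radius $Sw$ to $H$, and with radius $a=S\eps$ to $He^{-\lambda\varphi}$. Since $h(t)\le m_jt^j$, we get
\begin{equation}\label{eq:upper}
|\partial^\alpha f_k|\le2S^{-|\alpha|}M_{|\alpha|}\quad\mbox{on }[-1,1]^2.
\end{equation}

{\it Lower bound for $g_k$.} Let $2l$ be the even number among $k-1$ and $k$. Then $h(w)=m_{2l}w^{2l}$. Since $b^q=2^{q+2}a^2$, we have $\lambda b^q\ge2(l+1)$, and therefore
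\begin{equation}\label{eq:lower}
\begin{split}
|\partial_x^{2l}g_k(0,b)|&=H(b)\frac{(2l)!}{l!}\int_0^\lambda s^le^{-sb^q}\,ds\\
&\ge\tfrac12e^{-k}M_{2l}\,w^{2l}b^{-ql}\ge(cS)^{2l}M_{2l}.
\end{split}
\end{equation}

Each $f_k$ is entire and $S\to\infty$. So (\ref{eq:upper}) shows that $f_\gamma=\sum_k\gamma_kf_k$ belongs to $\E_2^{(M)}$ for every real $\gamma\in\ell^1$. It vanishes where $\varphi$ does. Since $\varphi(0,b)\ne0$, the functionals
$$\Lambda_k(\gamma)=\frac{\partial_x^{2l}(f_\gamma/\varphi)(0,b)}{S^lM_{2l}}$$
are continuous on $\ell^1$. If every $f_\gamma$ belonged to $\varphi\,\E_2^{\{M\}}$, they would be pointwise bounded, hence uniformly bounded. But $\|\Lambda_k\|\ge(c^2S)^l\to\infty$ by (\ref{eq:lower}).
\end{proof}

\begin{theorem}\label{th:negative}
Assume that {\rm(\ref{N})} fails, and let $n\ge2$. For some odd $q$ and $\psi(t)=(t^q,-t^2,0,\dots,0)$, the kernel of $C_\psi$ in $\E_n^{[M]}$ is not finitely generated.
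\end{theorem}

\begin{proof}
Restriction to $\R^2$ maps this kernel onto the corresponding kernel in two variables, so we may take $n=2$. Let $q$ and $\varphi$ be as in Lemma \ref{lem:loss}, and let $I=\ker C_\psi$. By that lemma, $I/(\varphi)\ne0$.

Let $f\in I$. The even part of the identity $\hat f(t^q,-t^2)=0$ shows that $f(0,y)=y^q\beta(y)$ with $\beta\in\E_1^{[M]}$. Hence $f-\beta\varphi=xf_1$, and $f_1\in I$. So the module $I/(\varphi)$ equals $x\cdot I/(\varphi)$. By Nakayama's lemma it is not finitely generated.
\end{proof}

\section{Holomorphic approximation}

From now on $M$ satisfies (\ref{N}) and $\E_n=\E_n^{\{M\}}$. A quantity depending on a parameter $\eps\to0$ is {\it negligible} if, for some $C$, its modulus is at most $h(C\eps)$ for all small $\eps$. The parameter may also run through a sequence. Condition (\ref{N}) is used only through the next lemma.

\begin{lemma}\label{lem:negl}
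If $a$ is negligible, $N\ge0$ and $0<\theta<1$, then
$$\eps^{-N}|a|^{\exp(-\eps^{-\theta})}$$
is negligible. In particular, so is $\eps^{-N}|a|^c$ for every $c>0$.
\end{lemma}

\begin{proof}
Take $\theta<\theta'<1$ and let $A$ be the supremum in (\ref{N}) for $\theta'$. If $t$ is small and $k=\kappa(t)$, then $1/t<\mu_{k+1}\le A\mu_k\le A/t$. Condition (\ref{N}) at the index $k+1$ now gives $\kappa(t/A^2)\ge\kappa(t)\exp(t^{-\theta'})$. By (\ref{eq:L}),
$$L\big(t/(eA^2)\big)\ge L(t)\exp(t^{-\theta'})/\log(1/t).$$
Given $C$, put $C'=eA^2C$ and $t=C'\eps$. For small $\eps$ we obtain
$$\exp(-\eps^{-\theta})L(C\eps)\ge2L(C'\eps)\ge L(C'\eps)+N\log(1/\eps).\qedhere$$
\end{proof}

We consider the tubes $T(\rho,\eps)=\{z\in\C^n:|\re z|<\rho,\ |\im z|<\eps\}$. For a multi-index $e\ne0$ we put
$$T^e(\rho,\eps)=\{z\in T(\rho,\eps):|z^e|<\eps\},$$
and we put $T^0=T$.

\begin{definition}
An {\it approximating family} consists of bounded holomorphic functions $F_\eps$ on $T^e(\rho,\eps)$, for a fixed $\rho>0$ and all small $\eps>0$, such that for some $C$
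\begin{equation}\label{eq:coherent}
|F_\eps-F_{\eps'}|\le h(C\eps)\quad\mbox{on }T^e(\rho,\eps'),\qquad\eps'<\eps.
\end{equation}
Two families are identified if their difference is uniformly negligible on $T^e(\rho',\eps)$ for some $\rho'>0$. The classes form a ring $\A_n^e$.
\end{definition}

The following remarks will be used without further comment.

\begin{itemize}
\item An approximating family is uniformly bounded. The family $(F_{B\eps})_\eps$, $B>1$, represents the same element. So we may assume that a representative is defined, and satisfies (\ref{eq:coherent}), on domains wider by any fixed factor.
\item By Lemma \ref{lem:negl} and dyadic summation, it suffices to check (\ref{eq:coherent}) for $\eps'\ge\eps/2$. The Cauchy inequalities then show that all derivatives of a representative are approximating families, with $\rho/2$ in place of $\rho$. In particular, each derivative is uniformly bounded.
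\item The limits of the Taylor coefficients of $F_\eps$ at $0$ define a ring homomorphism $\A_n^e\to\C[[z]]$, written $F\mapsto\hat F$.
\item Let $g\in\A_n^0$ and $\zeta\in(\A_k^e)^n$, with $\hat\zeta(0)=0$ and $\im\zeta_\eps=O(\eps)$ uniformly. For large $B$, the family $g_{B\eps}\circ\zeta_\eps$ defines an element $g\circ\zeta\in\A_k^e$, because the $g_{B\eps}$ are uniformly Lipschitz. Its Taylor series is $\hat g\circ\hat\zeta$.
\end{itemize}

\begin{lemma}\label{lem:approx}
An approximating family on $T(\rho,\eps)$ converges on the real ball $|x|<\rho/2$ to a function of Roumieu class $M$. Taking this limit is an isomorphism from $\A_n^0$ onto $\E_n\otimes\C$.
\end{lemma}

\begin{proof}
Let $\eps_i=2^{-i}\eps_0$ with $\eps_0$ small. On the real ball, the Cauchy inequalities give
$$|\partial^\alpha(F_{\eps_{i+1}}-F_{\eps_i})|\le\alpha!\,(C/\eps_i)^{|\alpha|}h(C\eps_i)\le C_1^{|\alpha|+1}|\alpha|!\,m_{|\alpha|+1}\,\eps_i.$$
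Summing over $i$ and using (W2), we obtain the first assertion.

If the limit is zero, $F_\eps$ is negligible on the real ball. The two-constants theorem, applied in discs of radius $\eps$ with a real diameter, and Lemma \ref{lem:negl} show that $F_\eps$ is negligible on $T(\rho/4,\eps/2)$. So the map is injective.

Now let $f\in\E_n$. By (W2), $f$ and its first derivatives satisfy the estimates $|\partial^\alpha\,\cdot\,|\le A^{|\alpha|+1}M_{|\alpha|}$ on some ball $|x|<2\rho$. Put $B=4An$, $k=\kappa(B\eps)$ and
$$G_\eps(x+iy)=\sum_{|\alpha|\le k}\partial^\alpha f(x)\frac{(iy)^\alpha}{\alpha!}.$$
On $T(2\rho,2\eps)$ the terms of degree $j$ add up to at most $A2^{-j}m_j(B\eps)^j$, and $m_j(B\eps)^j$ is nonincreasing for $j\le k$. Hence the $G_\eps$ are bounded, and $|G_\eps-G_{\eps'}|\le Ah(B\eps)$ on $T(2\rho,2\eps')$.

Only terms with $|\alpha|=k$ survive in $\bar\partial G_\eps$, so $|\bar\partial G_\eps|\le Ch(B\eps)$. The tube is convex. By \cite[Theorem 4.4.2]{hormander} we can solve $\bar\partial v_\eps=\bar\partial G_\eps$ on it with $\|v_\eps\|_{L^2}\le Ch(B\eps)$. The interior estimate
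$$|v_\eps(z)|\le C\big(\eps^{-n}\|v_\eps\|_{L^2}+\eps\sup|\bar\partial v_\eps|\big)$$
shows that $v_\eps$ is negligible on $T(\rho,\eps)$. Thus $F_\eps=G_\eps-v_\eps$ is an approximating family with limit $f$.
\end{proof}

We identify $f\in\E_n$ with its class in $\A_n^0$ and write $f_\eps$ for a representative. Every identity in $\E_n$ then holds on tubes up to a negligible error. By restriction, $f$ also defines an element of each $\A_n^e$.

The next result is the identity principle on which the proof rests.

\begin{proposition}\label{prop:identity}
Let $e\ne0$ and $F\in\A_n^e$ with $\hat F=0$. Then, for some $\rho>0$, $F_\eps$ is uniformly negligible on $\R^n\cap T^e(\rho,\eps)$.
\end{proposition}

\begin{proof}
Take a representative defined on $T^e(4\rho,B\eps)$, with $B$ large and $|F_\eps|\le1$. Suppose $e_j>0$. For every $l$, the restriction of $\partial_j^lF_\eps$ to $\{u_j=0\}$ is an approximating family on tubes in $n-1$ variables. By Lemma \ref{lem:approx} it converges, on the real ball of radius $\rho$, to a function of class $M$. This function has zero Taylor series, so it vanishes by the Denjoy--Carleman theorem.

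Let $u\in\R^n\cap T^e(\rho,\eps)$. Choose $j$ with $e_j>0$ and $|u_j|\le\eps^{1/|e|}$. For $\eps'\le\eps$, let $g_{\eps'}(s)=\sum_lc_l(\eps')s^l$ be the function $F_{\eps'}$ evaluated at $u$ with $u_j$ replaced by $s$. It is holomorphic for $|s|\le\eps'$, and we have just seen that $c_l(\eps')\to0$ as $\eps'\to0$.

Let $C\ge1$ be the constant in (\ref{eq:coherent}) and $k=\kappa(C\eps)$. Then $h(2^{-i}C\eps)\le2^{-ik}h(C\eps)$. For $l<k$, telescoping gives
$$|c_l(\eps)|\le\sum_{i\ge0}(2^{i+1}/\eps)^l\,2^{-ik}h(C\eps)\le2(2/\eps)^lh(C\eps).$$
For $l\ge k$ we use $|c_l(\eps)|\le\eps^{-l}$. Thus
$$|g_\eps(s)|\le\delta:=4h(C\eps)+2\cdot4^{-k},\qquad|s|\le\eps/4.$$
By (\ref{eq:L}), $4^{-k}\le h(C\eps)^{1/\log(1/\eps)}$. So $\delta$ is negligible by Lemma \ref{lem:negl}.

Since $B$ is large, $g_\eps$ is holomorphic and bounded by $1$ within distance $\eps$ of the segment from $0$ to $u_j$. By the three circles theorem, a bound $\delta$ on a disc of radius $\eps/4$ centered on this segment gives the bound $\delta^{1/2}$ on the concentric disc of radius $\eps/2$. We reach $u_j$ in at most $4\eps^{1/|e|-1}+1$ such steps. Therefore
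$$|F_\eps(u)|\le\delta^{\exp(-\eps^{-\theta})},\qquad\theta=1-\frac1{2|e|},$$
for small $\eps$, and this is negligible by Lemma \ref{lem:negl}.
\end{proof}

\section{A sufficient condition for division}

The first lemma is due to H\"ormander \cite{generators}. We recall the argument in order to keep track of the constants.

Let $\Omega$ be a convex open subset of the unit ball of $\C^n$. Let $\Gamma=(\Gamma_0,\dots,\Gamma_s)$ be holomorphic on $\Omega$, with $|\Gamma|>0$ and $|\Gamma|+|d\Gamma|\le C_0$. We write $\iota$ for the interior product with $\Gamma$ on the exterior algebra of $\C^{s+1}$, and
$$\|A\|_l^2=\int_\Omega|A|^2|\Gamma|^{-2l}.$$

\begin{lemma}\label{lem:koszul}
Let $l\ge0$ and let $A:\Omega\to\Lambda^k\C^{s+1}$ be holomorphic, with $\iota A=0$ and $\|A\|_{l+2n+1}<\infty$. Then $A=\iota B$ for a holomorphic $B:\Omega\to\Lambda^{k+1}\C^{s+1}$ with $\|B\|_l\le C\|A\|_{l+2n+1}$. The constant depends only on $n$, $s$, $l$ and $C_0$.
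\end{lemma}

\begin{proof}
We prove the same statement for $\bar\partial$-closed $(0,j)$-forms, with $2(n-j)+1$ in place of $2n+1$, by descending induction on $j$. Put $B_0=|\Gamma|^{-2}\,\overline\Gamma\wedge A$, so that $\iota B_0=A$. If $j=n$, take $B=B_0$.

Otherwise, $A'=\bar\partial B_0$ is $\bar\partial$-closed, $\iota A'=0$ and $|A'|\le C|A||\Gamma|^{-2}$. By induction, $A'=\iota B'$ with $\bar\partial B'=0$ and $\|B'\|_l\le C\|A\|_{l+2(n-j)+1}$. The weight $l\log|\Gamma|^2$ is plurisubharmonic. So \cite[Theorem 4.4.2]{hormander} gives $V$ with $\bar\partial V=B'$ and $\|V\|_l\le C\|B'\|_l$. Take $B=B_0-\iota V$.
\end{proof}

We fix $K=4n+2$ for the rest of the paper.

\begin{proposition}\label{prop:division}
Let $g,p_1,\dots,p_s\in\E_n$ and $p=(p_1,\dots,p_s)$. Assume that, for some $\rho,C>0$ and all small $\eps$,
\begin{equation}\label{eq:hyp}
|g_\eps|\le\big(|p_\eps|/\eps\big)^K+h(C\eps)\quad\mbox{on }T(\rho,\eps).
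\end{equation}
Then $g$ belongs to the ideal $(p_1,\dots,p_s)$ of $\E_n$.
\end{proposition}

\begin{proof}
We may take $\rho$ small. Let $\eps_k=2^{-k}$ with $k\ge k_0$ large, and write $T_k$, $g^k$, $p^k$ for the tube and the representatives at $\eps_k$. By Lemma \ref{lem:negl} we can choose $\delta_k=h(C'\eps_k)$ so that the last term of (\ref{eq:hyp}) is at most $\delta_k^K$, and so are $|g^{k+1}-g^k|$ and $|p^{k+1}-p^k|$ on $T_{k+1}$.

Put $\Gamma^k=(\delta_k,p_1^k,\dots,p_s^k)$. Then $|g^k|\le2\eps_k^{-K}|\Gamma^k|^K$. Lemma \ref{lem:koszul} gives holomorphic functions $A_j^k$ on $T_k$ with
$$g^k=\delta_kA_0^k+\sum_{j\ge1}p_j^kA_j^k,\qquad\|A^k\|_{2n+1}\le C\eps_k^{-K}.$$
These solutions need not converge, so we correct them.

On $T_{k+1}$ put $E_j=A_j^{k+1}-A_j^k$ for $j\ge1$, and $E_0=-\delta_k^{-1}\sum_{j\ge1}p_j^kE_j$. Subtracting the equations for $k$ and $k+1$, we find
$$|E_0|\le\delta_k^{K-1}+C|A^{k+1}|+|A^k|.$$
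Moreover $\delta_k\le|\Gamma^k|$ and $|\Gamma^{k+1}|\le2|\Gamma^k|$. Hence, with respect to $\Gamma^k$, we have $\iota E=0$ and $\|E\|_{2n+1}\le C\eps_k^{-K}$. A second application of Lemma \ref{lem:koszul} gives a holomorphic antisymmetric matrix $B^k$ on $T_{k+1}$ with
$$E_j=\delta_kB^k_{0j}+\sum_{i\ge1}p_i^kB^k_{ij},\qquad\|B^k\|_{L^2}\le C\eps_k^{-K}.$$
On $T_k$ define $S^k=\sum_{k_0\le l<k}B^l$ and $\tilde A_j^k=A_j^k-\sum_{i\ge1}p_i^kS^k_{ij}$ for $j\ge1$. Then
$$\tilde A_j^{k+1}-\tilde A_j^k=\delta_kB_{0j}^k-\sum_{i\ge1}(p_i^{k+1}-p_i^k)S_{ij}^{k+1}.$$
This has $L^2(T_{k+1})$ norm at most $C\eps_k^{-K}\delta_k$. By the mean value inequality it is uniformly negligible on $T(\rho/2,\eps_{k+2})$. So the $\tilde A_j^k$ form an approximating family, whose limit $a_j$ lies in $\E_n\otimes\C$ by Lemma \ref{lem:approx}.

By antisymmetry, $\sum_{j\ge1}p_j^k\tilde A_j^k=g^k-\delta_kA_0^k$. In the limit $g=\sum_jp_ja_j$, and we take real parts.
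\end{proof}

\section{Noetherian classes}

Suppose that $\E_n$ is not Noetherian. By Zorn's lemma there is an ideal $\pp$ that is maximal among those which are not finitely generated. We use Cohen's results that such an ideal is prime, and that a ring whose prime ideals are finitely generated is Noetherian \cite[\S3]{crt}. We put $\hat\pp=\pp\,\R[[x]]$. Our aim is to show that $\pp$ is finitely generated after all.

\begin{lemma}\label{lem:algebra}
After renumbering the coordinates, there are $p_1,\dots,p_s\in\pp$ generating $\hat\pp$, an integer $1\le r\le\min(s,n-1)$ and a germ $\Delta\in\mm\setminus\pp$ with the following properties. Write $J=(p_1,\dots,p_s)$, $\varphi=(p_1,\dots,p_r)$ and $\Delta_0=\det(\partial_jp_i)_{i,j\le r}$.
\begin{itemize}
\item[(a)] $\Delta$ is a coordinate times a positive power of $\Delta_0$.
\item[(b)] $\pp=J+\Delta^k\pp$ for every $k\in\N$.
\item[(c)] $\Delta\hat\pp\subset(\varphi)+\hat\pp^2$ in $\R[[x]]$.
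\item[(d)] $\Delta J\subset(\varphi)+J^2+(\Delta^4)$ in $\E_n$.
\item[(e)] There are $n-r-1$ linear forms, written $\ell$, such that $p$, $\Delta$ and $\ell$ generate an ideal of finite codimension in $\R[[x]]$.
\end{itemize}
\end{lemma}

\begin{proof}
Clearly $\pp\ne0$ and $\pp\ne\mm$. The domain $\E_n/\pp$ is Noetherian, so its completion $\R[[x]]/\hat\pp$ is flat over it. Hence every minimal prime $\QQ$ of $\hat\pp$ satisfies $\QQ\cap\E_n=\pp$.

Let $r$ be the largest size of a Jacobian minor of elements of $\pp$ that does not lie in $\pp$. We have $r\ge1$. Otherwise $\pp$ would be stable under differentiation, and by quasianalyticity it would contain a unit. Choose $p_1,\dots,p_r$ and the numbering so that $\Delta_0\notin\pp$. For $k>r$ the derivations
$$f\mapsto\det\frac{\partial(p_1,\dots,p_r,f)}{\partial(x_1,\dots,x_r,x_k)}=\Delta_0\,\partial_kf+\sum_{j\le r}c_{kj}\,\partial_jf$$
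preserve $\pp$, hence $\hat\pp$. By Seidenberg's theorem \cite{seidenberg} they preserve each minimal prime $\QQ$ of $\hat\pp$. They are linearly independent modulo $\QQ$, so the Jacobian matrix of $\QQ$ has rank $r$ modulo $\QQ$. For a prime of $\R[[x]]$ this rank equals the height, by Nagata's Jacobian criterion \cite[\S30]{crt}. So $\QQ$ has height $r$.

The ring $R=(\R[[x]]/(\varphi))[1/\Delta_0]$ is regular, hence a finite product of domains, and its minimal primes have height $r$ in $\R[[x]]$. Thus the minimal primes of $\hat\pp R$ are minimal primes of $R$. In each factor, $\hat\pp R$ is therefore zero or the unit ideal. So $\hat\pp R=\hat\pp^2R$, which means that $\Delta_0^N\hat\pp\subset(\varphi)+\hat\pp^2$ for some $N\ge1$.

Choose a coordinate $x_i\notin\pp$ and put $\Delta=x_i\Delta_0^N$. This gives (a) and (c). Since $\Delta\in\mm$ lies in no $\QQ$, we have $r<n$ and $\dim\R[[x]]/(\hat\pp,\Delta)\le n-r-1$. Generic linear forms then give (e).

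The ideal $\pp+(\Delta)$ is finitely generated. So we can add elements $p_{r+1},\dots,p_s$ of $\pp$ in such a way that $J$ generates $\hat\pp$ and $J+(\Delta)=\pp+(\Delta)$. As $\pp$ is prime and $\Delta\notin\pp$, we get $\pp=J+\Delta\pp$. Iteration gives (b).

Finally, let $I=(\varphi)+J^2+(\Delta^4)$. A prime containing $I$ contains $\pp+(\Delta)$, so it is finitely generated. Thus $\E_n/I$ is Noetherian, and $\E_n\cap I\,\R[[x]]=I$ by Krull's intersection theorem. Now (d) follows from (c).
\end{proof}

We fix $f\in\pp$ and representatives of $f,p_1,\dots,p_s$ on $T(\rho,4\eps)$, with bounded derivatives. For $\Delta$, and for any other germ given by a polynomial in the coordinates and the derivatives of $f$ and the $p_j$, we use the representative given by the same polynomial.

A {\it test sequence} is a sequence $(z_\nu,\eps_\nu)\to(0,0)$ with $\eps_\nu>0$ and $|\im z_\nu|\le3\eps_\nu$. We drop the index $\nu$, write $f(z)$ for $f_{\eps_\nu}(z_\nu)$, and understand all inequalities for large $\nu$. A sequence is negligible as soon as each of its subsequences has a negligible subsequence. So we may pass to subsequences when proving negligibility.

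We need resolution of singularities in the following form.

\begin{lemma}\label{lem:resolution}
Let $(a_i,b_i)$ be finitely many pairs in $\E_k\otimes\C$. Let $v_\nu\to0$ in $\R^k$, with $b_i(v_\nu)\ne0$ and $a_i(v_\nu)=O(|b_i(v_\nu)|)$. After passing to a subsequence, there are $\sigma\in(\E_k)^k$ with $\sigma(0)=0$ and points $u_\nu\to0$ with $\sigma(u_\nu)=v_\nu$, such that each $b_i\circ\sigma$ is a monomial times a unit and divides $a_i\circ\sigma$.
\end{lemma}

\begin{proof}
Consider the real and imaginary parts of all $a_i$ and $b_i$, together with their pairwise differences. Let $P$ be the product of those that are not zero. By \cite[Section 5]{bm}, there is a proper surjective map $\sigma$ of class $\{M\}$ onto a neighborhood of $0$ such that $P\circ\sigma$ is locally a monomial times a unit. Lift the $v_\nu$, take a convergent subsequence, and use such coordinates centered at its limit.

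Each factor of $P\circ\sigma$ is a monomial times a unit. Because the differences were included, the monomials of the real and imaginary parts are totally ordered by divisibility \cite[Lemma 4.7]{bm88}. So the nonzero germs among the $a_i\circ\sigma$ and $b_i\circ\sigma$ are monomials times units, and they are also totally ordered. If $b_i\circ\sigma$ did not divide $a_i\circ\sigma$, we would have $b_i(v_\nu)=o(|a_i(v_\nu)|)$, contrary to the hypothesis.
\end{proof}

We first show that $f$ is negligible on the variety where $\Delta$ is not too small.

\begin{lemma}\label{lem:regular}
Let $N\in\N$. If a test sequence satisfies
$$\varphi(z)=0,\qquad|p(z)|\le|\Delta(z)|^2,\qquad|\Delta(z)|\ge\eps^N,$$
then $f(z)$ is negligible.
\end{lemma}

\begin{proof}
{\it Step 1: an approximate parametrization.} Put $a=2N+1$ and $q=2a$. For $g\in\E_n$ define
$$g^*(x,y)=\sum_{|\alpha|<q}\partial^\alpha g(x)\frac{(iy)^\alpha}{\alpha!}.$$
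Along the test sequence $z=x+iy$ we have $g(z)=g^*(x,y)+O(\eps^q)$. We apply Lemma \ref{lem:resolution} in the variables $(x,y,t)\in\R^{2n+1}$, at the points $(\re z_\nu,\im z_\nu,\eps_\nu)$, to the pairs
$$(y_j,t),\qquad(t^N,\Delta^*),\qquad(\varphi_j^*,t^q),\qquad(p_j^*,(\Delta^*)^2).$$
From now on $x,y,t$ denote the components of $\sigma$, which are functions of $u$. We have $t=u^e\cdot\mbox{unit}$ with $e\ne0$, and $t$ divides $y$.

We work in the ring $\A=\A_{2n+1}^e$. On $T^e(\rho,\eps)$, with $\rho$ small, we have $t_\eps=O(\eps)$. Hence $1+t\A$ consists of units, and $\zeta=x+iy$ satisfies $\im\zeta_\eps=O(\eps)$. So $g\circ\zeta\in\A$ is defined for $g\in\E_n$. Taylor's formula with integral remainder gives
$$g\circ\zeta\equiv g^*\circ\sigma\pmod{t^q\A}.$$
As $\Delta^*\circ\sigma$ divides $t^N$, it differs from $\Delta\circ\zeta$ by a unit factor. Therefore, in $\A$,
\begin{equation}\label{eq:divides}
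\Delta\circ\zeta\mid t^N,\qquad(\Delta\circ\zeta)^2\mid p_j\circ\zeta,\qquad\varphi\circ\zeta=t^{2a}\beta\ \mbox{ with }\beta\in\A^r.
\end{equation}

{\it Step 2: an exact parametrization.} Let $A=(\partial_jp_i\circ\zeta)_{i,j\le r}$. Its determinant divides $t^N$, so there is a matrix $B$ over $\A$ with $AB=t^NI$. We identify $w\in\C^r$ with $(w,0)\in\C^n$. For $|w|\le1$, Taylor's formula gives
$$\varphi(\zeta+t^aw)=\varphi\circ\zeta+t^aAw+t^{2a}Q(w).$$
The integral remainders $Q_\eps(u,w)$ are holomorphic, uniformly Lipschitz in $w$, and $O(|w|^2)$. They satisfy (\ref{eq:coherent}) uniformly in $w$. Consider the equation
\begin{equation}\label{eq:fixed}
w=-t^{a-N}B\big(\beta+Q(w)\big).
\end{equation}
Since $t_\eps=O(\eps)$, the right-hand side is a contraction of the closed unit ball, with constant $1/2$, for small $\eps$. Its fixed point $w_\eps(u)$ is holomorphic in $u$. It satisfies (\ref{eq:coherent}) because the contractions do. Thus $w\in\A^r$, and $\tilde\zeta=\zeta+t^aw$ satisfies $\varphi\circ\tilde\zeta=0$ in $\A$.

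{\it Step 3: $f$ vanishes formally on it.} Let $\tau:\R[[x]]\to\C[[u]]$ be the substitution of the Taylor series of $\tilde\zeta$. Then $\tau(\varphi)=0$. By (\ref{eq:divides}), $t^a$ is a multiple of $t(\Delta\circ\zeta)^2$. Hence $d=\tau(\Delta)$ is a unit times the Taylor series of $\Delta\circ\zeta$, and $\tau(p_j)\in(d^2)$. In particular $d\ne0$ and $d(0)=0$.

Let $\mathfrak a$ be the ideal generated by $\tau(\hat\pp)$. By Lemma \ref{lem:algebra}(c), $d\mathfrak a\subset\mathfrak a^2\subset d^2\mathfrak a$. So $\mathfrak a\subset d\mathfrak a$, and $\mathfrak a=0$ by Nakayama's lemma. Thus $f\circ\tilde\zeta$ has zero Taylor series.

{\it Step 4: conclusion.} The points $u_\nu$ are real and $u_\nu^e=O(\eps_\nu)$. So we can evaluate elements of $\A$ at $u_\nu$, with parameter $C\eps_\nu$ for a large fixed $C$. By Proposition \ref{prop:identity}, $f\circ\tilde\zeta$ is negligible there.

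Up to negligible errors, $t(u_\nu)=\eps_\nu$ and $\zeta(u_\nu)=z_\nu$. Since $\varphi(z)=0$, (\ref{eq:divides}) shows that $\beta(u_\nu)$ is negligible. By (\ref{eq:fixed}), $|w|\le C\eps(|\beta|+|w|^2)$, so $w(u_\nu)$ is negligible too. Hence $\tilde\zeta(u_\nu)-z_\nu$ is negligible, and so is $f(z)$.
\end{proof}

The lower bound on $\Delta$ will be removed by the maximum principle. For this we need to know that $G=(p,\Delta,\ell)$ cannot be nearly constant on a long connected set.

\begin{lemma}\label{lem:continua}
There is $N\in\N$ with the following property. For a test sequence with $|\im z|\le2\eps$, every connected subset of the closed ball $\overline B(z,\eps)$ that contains $z$ and meets the boundary sphere has a point $z'$ with $|G(z')-G(z)|\ge\eps^{N-1}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:algebra}(e), the formal ideal of $G$ contains all monomials of some degree $k$. Let $D$ be the dimension of the space $\mathcal P$ of complex polynomials in $w\in\C^n$ of degree less than $k$. Then, modulo terms of degree greater than $D$, every polynomial is the sum of an element of $\mathcal P$ and a polynomial combination of the $\hat G_i(w)$.

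This says that a linear map between finite-dimensional spaces is surjective. The Taylor coefficients of $G_i(z+w)-G_i(z)$ converge to those of $\hat G_i$. So the statement remains true for these functions, with uniformly bounded coefficients.

Apply it to $1,w_j,\dots,w_j^D$. The $D+1$ remainders in $\mathcal P$ are linearly dependent. Hence there is a polynomial $Q_j$ of degree at most $D$, whose coefficient vector has norm $1$, such that
$$|Q_j(w_j)|\le C|G(z+w)-G(z)|+C\eps^{D+1},\qquad|w|\le\eps.$$
For some $j$, the function $|w_j|$ takes all values in $[0,\eps/\sqrt n]$ on the connected set. So $w_j$ takes there $D+1$ values at mutual distances at least $c\eps$. By Lagrange interpolation, $|Q_j|\ge c\eps^D$ at one of them. We can take $N=D+2$.
\end{proof}

\begin{proposition}\label{prop:small}
If a test sequence satisfies $|\im z|\le2\eps$, $\varphi(z)=0$ and $|p(z)|\le|\Delta(z)|^2$, then $f(z)$ is negligible.
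\end{proposition}

\begin{proof}
By parts (b) and (d) of Lemma \ref{lem:algebra}, and by Lemma \ref{lem:negl}, there is a negligible $\delta>0$ such that on $\overline B(z,\eps)$
\begin{align}
|f|&\le C(|p|+|\Delta|+\delta),\label{eq:i}\\
|\Delta||p|&\le C(|\varphi|+|p|^2+|\Delta|^4+\delta^4).\label{eq:ii}
\end{align}
Take $N$ from Lemma \ref{lem:continua}. If $|\Delta(z)|\le\delta$ we use (\ref{eq:i}), and if $|\Delta(z)|\ge\eps^N$ we use Lemma \ref{lem:regular}. So we may assume $\delta<|\Delta(z)|<\eps^N$. Let $W$ be the connected component of $z$ in the compact set
$$\{z'\in\overline B(z,\eps):\ \varphi(z')=0,\ \ell(z')=\ell(z),\ \delta\le|\Delta(z')|\le\eps^N\}.$$
On this set, (\ref{eq:ii}) shows that $|p|\le|\Delta|^2$ implies $|p|\le3C|\Delta|^3<|\Delta|^2$. The condition $|p|\le|\Delta|^2$ is therefore both open and closed, and it holds throughout $W$. Hence $|G-G(z)|\le4\eps^N$ on $W$. By Lemma \ref{lem:continua}, $W$ does not meet the boundary sphere.

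The analytic set $\{\varphi=0,\ \ell=\ell(z)\}$ is defined by $n-1$ equations, so it has positive dimension at each of its points. The part of $W$ where $\delta<|\Delta|<\eps^N$ is open in it. By the maximum principle on analytic sets, there is $z'\in W$ with $|f(z)|\le|f(z')|$ and $|\Delta(z')|\in\{\delta,\eps^N\}$. The points $z'$ form a test sequence. So $f(z')$ is negligible, by (\ref{eq:i}) in the first case and by Lemma \ref{lem:regular} in the second.
\end{proof}

\begin{proposition}\label{prop:final}
$\Delta^{7K}f\in J$.
\end{proposition}

\begin{proof}
Let $D_1,\dots,D_r$ be the combinations of $\partial_1,\dots,\partial_r$, with coefficients in $\Delta_0^{-1}\E_n$, such that $D_ip_j=\delta_{ij}$ for $i,j\le r$. These are the partial derivatives with respect to $\varphi$. We have $\Delta^{2|\alpha|}D^\alpha f\in\E_n$. Hence
$$g=\Delta^{7K}\sum_{\alpha\in\N_0^r,\ |\alpha|<K}\frac{(-\varphi)^\alpha}{\alpha!}D^\alpha f$$
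belongs to $\Delta^{5K}\E_n$, and $g\equiv\Delta^{7K}f$ modulo $J$. By Proposition \ref{prop:division}, it suffices to prove (\ref{eq:hyp}).

If (\ref{eq:hyp}) failed with $\rho=1/\nu$ and $C=\nu$ for every $\nu$, we would find a test sequence with $|\im z|\le\eps$ and
\begin{equation}\label{eq:bad}
|g(z)|>\big(|p(z)|/\eps\big)^K+h(\nu\eps).
\end{equation}
Write $d=|\Delta(z)|$, which tends to $0$. Since $|g(z)|\le Cd^{5K}\le d^{4K}$, (\ref{eq:bad}) forces $|p(z)|<\eps d^4$.

Consider $\Psi(w)=\varphi(z+w)$ for $w\in\C^r$, $|w|\le\eps d$. Its second derivatives are bounded, and $\|\Psi'(0)^{-1}\|\le C/d$ by Lemma \ref{lem:algebra}(a). By the inverse function theorem, $\Psi$ has a holomorphic inverse on the ball of center $\varphi(z)$ and radius $c\eps d^2$, with Lipschitz constant $C/d$. This ball contains $0$, because $|\varphi(z)|<\eps d^4$.

The point $z'=z+\Psi^{-1}(0)$ satisfies $\varphi(z')=0$ and $|z'-z|\le C\eps d^3$. Hence $|\Delta(z')|\ge d/2$ and $|p(z')|\le C\eps d^3\le|\Delta(z')|^2$. By Proposition \ref{prop:small}, $f(z')$ is negligible.

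The function $f(z+\Psi^{-1}(\cdot))$ is bounded and holomorphic on the ball, and its Taylor coefficients at the center are $D^\alpha f(z)/\alpha!$. Evaluating it at $0$ and using the Cauchy inequalities, we get
$$\Big|f(z')-\sum_{|\alpha|<K}\frac{(-\varphi(z))^\alpha}{\alpha!}D^\alpha f(z)\Big|\le C\Big(\frac{|\varphi(z)|}{\eps d^2}\Big)^K.$$
Thus $|g(z)|\le Cd^{5K}(|p(z)|/\eps)^K+|f(z')|$. This contradicts (\ref{eq:bad}) for large $\nu$.
\end{proof}

\begin{theorem}\label{th:positive}
If $M$ satisfies {\rm(\ref{N})}, then $\E_n^{\{M\}}$ and $\E_n^{(M)}$ are Noetherian for every $n$.
\end{theorem}

\begin{proof}
The germ $f\in\pp$ was arbitrary, and $K=4n+2$ does not depend on it. So $\Delta^{7K}\pp\subset J$. By Lemma \ref{lem:algebra}(b), $\pp=J$ is finitely generated. This contradiction proves the Roumieu case.

For the Beurling case we show that any finitely many germs of $\E_n^{(M)}$ lie in a ring $\E_n^{\{M'\}}\subset\E_n^{(M)}$ with $M'$ satisfying (\ref{N}). There is a nondecreasing sequence $1\le\lambda_k\to\infty$ such that their derivatives of order $k$ are bounded near $0$ by $CM_k/(\lambda_1\cdots\lambda_k)$. Put
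$$\lambda_1'=1,\qquad\lambda_k'=\min\Big(\lambda_k,\ \lambda_{k-1}'\sqrt{\mu_k/\mu_{k-1}}\Big),\qquad\mu_k'=\mu_k/\lambda_k'.$$
Both $\lambda_k'$ and $\mu_k'$ are nondecreasing and tend to infinity. Moreover $\mu_k'\le\mu_k$, and $\mu_l'/\mu_k'\le\mu_l/\mu_k$ for $l\ge k$. So $\mu'$ defines a quasianalytic weight sequence $M'$ with the required properties.

Now let $I$ be an ideal of $\E_n^{(M)}$, and choose $p_1,\dots,p_s\in I$ generating $I\,\R[[x]]$. Given $f\in I$, choose $M'$ for $f,p_1,\dots,p_s$. The ring $\E_n^{\{M'\}}$ is Noetherian, with completion $\R[[x]]$. So $f$ belongs to the ideal that the $p_j$ generate in it. Hence $I=(p_1,\dots,p_s)$.
\end{proof}

This completes the proof of Theorem \ref{th:main}. The last corollary shows that, under (\ref{N}), algebraic equations are solved with no loss of regularity. By Lemma \ref{lem:loss}, without (\ref{N}) this already fails for division by a polynomial.

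\begin{corollary}
Let $M$ satisfy {\rm(\ref{N})}. Then $\E_n^{[M]}$ is an excellent Henselian regular local ring of dimension $n$. In particular:
\begin{itemize}
\item[(a)] It is a unique factorization domain, and $\R[[x]]$ is faithfully flat over it.
\item[(b)] Every formal power series solution of a finite system of polynomial equations with coefficients in $\E_n^{[M]}$ agrees, to any prescribed order, with a solution in $\E_n^{[M]}$.
\end{itemize}
\end{corollary}

\begin{proof}
The ring is Noetherian with completion $\R[[x]]$, so it is regular of dimension $n$, and (a) follows. It is Henselian by the implicit function theorem. It contains its residue field $\R$ and has derivations with $\partial_ix_j=\delta_{ij}$, so it is excellent by \cite[Theorem 102]{ca}. Part (b) is the Artin approximation property, which holds in excellent Henselian local rings \cite{popescu}.
\end{proof}

\end{document}
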